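\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\LA}{\mathrm{LieAlgd}}
\newcommand{\Int}{\mathrm{Int}}
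\newcommand{\gal}{\mathfrak{gal}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cl}{\mathrm{cl}}

\title{Purely Inseparable Galois Theory for Noetherian Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jacobson's Galois theory classifies the intermediate fields of a purely inseparable extension of exponent one by restricted Lie algebroids. It has been extended to rings and varieties in exponent one, and to fields in arbitrary exponent.

We prove a Galois correspondence for all finite purely inseparable maps of Noetherian rings, with no hypothesis on exponent, flatness or singularities. More precisely, we identify complete derived intermediate algebras with the partition Lie algebroids satisfying one condition on the fibre of the anchor map. We deduce Lie-theoretic classifications of the syntomic, the regular and the normal intermediate covers. We also show that in characteristic $p$, the algebroids of any rank satisfying this condition are equivalent to towers of intermediate algebras for the powers of Frobenius.
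\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F/K$ be a finite extension of fields of characteristic $p$ with $F^p\subseteq K$. Jacobson \cite{Jac} proved that the assignment
\[ E\ \longmapsto\ \Der_E(F)\subseteq \Der_K(F) \]
is an inclusion-reversing bijection from intermediate fields to $F$-subspaces closed under brackets and $p$-th powers. A version for rings is due to Yuan \cite{Yuan}. The version for varieties, which matches quotients of height one with $p$-closed foliations, is a basic tool of geometry in characteristic $p$, see \cite{RS,Eke}.

When we only have $F^{p^e}\subseteq K$ for some $e>1$, derivations cannot distinguish $E$ from $EF^p$. Brantner and Waldron \cite{BW} solved this problem by replacing $\Der_E(F)$ with the shifted dual of the cotangent complex $L_{F/E}$, which carries the structure of a \emph{partition Lie algebroid}. They characterised the algebroids coming from intermediate fields by three conditions on their homotopy groups.

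It remains to treat rings and schemes in arbitrary exponent. One might hope to reduce this case to exponent one by cutting an extension into steps. This fails even for regular surfaces, as the steps can be forced to pass through singular rings.

\begin{example}\label{ex:intro}
Let $k$ be a perfect field of characteristic $p$ and let $q=p^m$ with $m\geq 1$. Consider
\[ A=k[[u,v]]\ \subset\ B=k[[x,y]],\qquad u=x^q(1+xy),\quad v=y^q(1+xy)^{-1}. \]
This is a purely inseparable extension of regular rings, of degree $q^2$. The $A$-linear derivations of $B$ are the multiples of $x\partial_x-y\partial_y$. They do not depend on $m$, and their ring of constants $k[[x^p,y^p,xy]]$ is singular. In fact, there is no regular ring strictly between $A$ and $B$, see Proposition \ref{prop:example}.

In contrast, every such extension of regular local rings of exponent one has a $p$-basis. This was conjectured by Kunz and proved by Kimura and Niitsuma \cite{KN}.
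\end{example}

In this article, we establish the Galois correspondence for arbitrary finite purely inseparable maps of Noetherian rings. In particular, we show that the three conditions of Brantner and Waldron, suitably read, classify the smooth purely inseparable quotients of a smooth variety.

\subsection{Statement of results}

\subsubsection*{Setup.}
We call a map $R\to B$ of Noetherian rings \emph{purely inseparable} if it is finite and $\Spec(B)\to\Spec(R)$ is a universal homeomorphism. The main examples are the finite extensions of $\mathbb{F}_p$-algebras with $B^{p^e}\subseteq R$, but we make no assumption on the characteristic. Let us fix such a map.

We write $\LA_{B/R}$ for the $\infty$-category of partition Lie algebroids constructed by Brantner, Magidson and Nuiten \cite{BMN}. Its objects are maps of pro-coherent $B$-modules
\[ \rho\colon \g\longrightarrow L_{B/R}^\vee[1], \]
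called \emph{anchor maps}, equipped with further structure. The facts that we use about them are stated in Appendix \ref{app}.

\subsubsection*{Intermediate algebras.}
An animated ring $A$ is \emph{Noetherian} if $\pi_0A$ is Noetherian and each $\pi_iA$ is a finitely generated $\pi_0A$-module.

\begin{definition}
An \emph{intermediate algebra} is a factorisation $R\to A\to B$ in animated rings such that
\begin{enumerate}
\item $A$ is Noetherian;
\item $\pi_0A$ is complete with respect to the ideal $I_A=\ker(\pi_0A\to B)$.
\end{enumerate}
Write $\Int_{B/R}$ for the $\infty$-category of intermediate algebras.
\end{definition}

The poset of ordinary $R$-subalgebras of $B$ is a full subcategory of $\Int_{B/R}$. Every intermediate algebra $A$ has a \emph{Galois algebroid} $\gal(B/A)\in\LA_{B/R}$, with anchor map $L_{B/A}^\vee[1]\to L_{B/R}^\vee[1]$, see Construction \ref{con:gal}.

\subsubsection*{The main theorem.}

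\begin{definition}
A partition Lie algebroid is \emph{admissible} if the fibre of its anchor map is the dual of a connective almost perfect module. Write $\LA^{\adm}_{B/R}$ for the full subcategory of admissible algebroids.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
Let $R\to B$ be a purely inseparable map of Noetherian rings. Then the Galois algebroid defines an equivalence of $\infty$-categories
\[ \gal(B/-)\colon \Int_{B/R}^{\op}\ \xrightarrow{\ \simeq\ }\ \LA^{\adm}_{B/R}. \]
In particular, every $R$-subalgebra of $B$ is determined by its Galois algebroid.
\end{theorem}

\subsubsection*{Intermediate covers.}
Let $f\colon X\to Z$ be a finite universal homeomorphism of Noetherian schemes. An \emph{intermediate cover} is a factorisation $X\to Y\to Z$ given by a quasi-coherent subalgebra of $f_*\cO_X$. We call it \emph{syntomic} if $X\to Y$ is flat and a local complete intersection. The $\infty$-category $\LA_{X/Z}$ is defined in Notation \ref{not:global}.

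\begin{theorem}\label{thm:syntomic}
The functor $Y\mapsto\gal(X/Y)$ identifies the poset of syntomic intermediate covers of $X\to Z$ with the full subcategory of $\LA_{X/Z}$ spanned by the algebroids $\g$ satisfying the following conditions:
\begin{enumerate}
\item \emph{(Vanishing)} $\g\simeq L^\vee[1]$ for a perfect complex $L$ of Tor-amplitude in $[0,1]$.
\item \emph{(Balance)} The rank of $L$ is zero.
\item \emph{(Injectivity)} The map $\Omega_{X/Z}\to\pi_0L$ dual to the anchor is surjective.
\end{enumerate}
If $X$ is regular, then these algebroids classify exactly the regular intermediate covers.
\end{theorem}

Taking $X\to Z$ to be a power of Frobenius, we obtain a classification of the smooth purely inseparable quotients of a smooth variety over a perfect field. The normal subalgebras of a normal domain are classified in Corollary \ref{cor:normal}.

\subsubsection*{Foliations of arbitrary rank.}
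Now let $B$ be an algebra of finite type over a perfect field $k$ of characteristic $p$. The relative Frobenius maps form a tower of purely inseparable maps
\[ \cdots\longrightarrow B^{(2)}\longrightarrow B^{(1)}\longrightarrow B^{(0)}=B. \]
A \emph{Frobenius tower} is a sequence of objects $A_e\in\Int_{B/B^{(e)}}$ for $e\geq0$, together with equivalences $A_{e+1}\otimes_{B^{(e+1)}}B^{(e)}\simeq A_e$ in $\Int_{B/B^{(e)}}$.

\begin{theorem}\label{thm:towers}
The assignment $(A_e)\mapsto\colim_e\gal(B/A_e)$ is an anti-equivalence from the $\infty$-category of Frobenius towers to $\LA^{\adm}_{B/k}$.
\end{theorem}

These theorems are related to earlier work as follows.
\begin{enumerate}[label=(\alph*)]
\item For fields, Theorem \ref{thm:syntomic} is the fundamental theorem of \cite{BW}, from which we take the names of the three conditions. For rings and varieties, correspondences in terms of restricted Lie algebroids are known in exponent one \cite{Yuan,RS,Eke}.

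\item Higher exponents have also been studied by means of higher derivations and differential operators in place of Lie algebroids. See \cite{Swe,GZ} for modular field extensions and \cite{Gra} for normal varieties. Towers of quotients interlaced with the powers of Frobenius appear in \cite{Eke,Gra}, and Theorem \ref{thm:towers} is a derived counterpart of this point of view.

\item The Koszul duality theorem \cite[Theorem 1.10]{BMN}, which extends \cite{BM}, treats algebras $A$ for which $\pi_0A\to B$ is \emph{surjective}. It therefore does not apply to any proper subring of $B$. The main theorem of \cite{BMN} integrates every algebroid to a formal moduli stack, but does not decide whether this stack comes from a ring.
\end{enumerate}

Our proof uses both results in (c). After base change along $R\to B$, the stack attached to an admissible algebroid becomes a formal thickening of $\Spec(B)$, so that Koszul duality represents it by a ring. We then descend this ring along the possibly non-flat map $R\to B$, using the descent theory of Mathew \cite{Mat} and Bhatt--Scholze \cite{BS}.

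\section{Purely inseparable descent}

In this section, we collect the descent and finiteness statements needed for Theorem \ref{thm:main}.

\begin{notation}
Until the end of Section \ref{sec:integration}, we fix a purely inseparable map $R\to B$ and put $X=\Spec(B)$. Tensor products are derived, and the classical tensor product is denoted by $\otimes^{\cl}$. Prestacks are $R$-prestacks, and their products are taken over $R$. We write $B^n=B^{\otimes_R(n+1)}$, so that $\Spec(B^\bullet)=X^{\bullet+1}$ is the \v{C}ech nerve of $X\to\Spec(R)$.

Recall that a module over a Noetherian animated ring is almost perfect if and only if it is bounded below with finitely generated homotopy groups. Hence $B^n$ is almost perfect over $R$, and also over $B^m$ along every cosimplicial structure map.
\end{notation}

\begin{remark}\label{rem:radicial}
Let $\overline A\subseteq B$ be an $R$-subalgebra. Since $\Spec(B)\to\Spec(\overline A)$ is surjective, both $R\to\overline A$ and $\overline A\to B$ are purely inseparable. We note two consequences.
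\begin{enumerate}
\item There is at most one $R$-algebra map from $\overline A$ to any reduced $R$-algebra. Indeed, the kernel of $\overline A\otimes^{\cl}_R\overline A\to\overline A$ is nilpotent.
\item The multiplication $\overline A\otimes_R^{\cl}B\to B$ has nilpotent kernel. Indeed, on spectra it is a section of a homeomorphism.
\end{enumerate}
\end{remark}

\subsection{Descent for modules}

\begin{proposition}\label{prop:descent}
Base change induces an equivalence $\Mod_R\simeq\Tot(\Mod_{B^\bullet})$. Moreover, the following hold for every $R$-module $M$:
\begin{enumerate}
\item If $M\otimes_RB$ is almost perfect over $B$, then $M$ is almost perfect.
\item If $M\otimes_RB$ is connective, then $M$ is connective.
\end{enumerate}
\end{proposition}

\begin{proof}
A finite surjective morphism of Noetherian schemes is an $h$-cover, and is hence descendable by \cite[Proposition 11.25]{BS}. By \cite[Propositions 3.20 and 3.22]{Mat}, this gives the asserted equivalence, and shows that $R$ is a retract of a partial totalisation $\Tot_m(B^\bullet)$. Thus $M$ is a retract of a finite limit of modules of the form
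\[ M\otimes_RB^n\simeq(M\otimes_RB)\otimes_BB^n. \]
In the situation of (1), these are almost perfect over $R$, and hence so is $M$.

In the situation of (2), we learn that $M$ is bounded below. If $N$ is its lowest homotopy group, then the homotopy group of $M\otimes_RB$ in the same degree is $N\otimes^{\cl}_RB$. It therefore suffices to show that a discrete module $N$ with $N\otimes_R^{\cl}B=0$ vanishes.

Suppose not, and let $J\subset R$ be maximal among the ideals with $N/JN\neq0$. Then $J$ is prime: if $ab\in J$ with $a,b\notin J$, then $R/J$ is an extension of $R/(J,a)$ by a quotient of $R/(J,b)$, which forces $N/JN=0$. The finite $R/J$-module $B/JB$ has positive rank, so it surjects onto a nonzero ideal $J'/J$ of $R/J$. Hence $N\otimes^{\cl}_RJ'/J=0$. As $N/J'N=0$ by maximality, we obtain the contradiction $N/JN=0$.
\end{proof}

\subsection{Recognising intermediate algebras}
Given an animated $R$-algebra $A$ and elements $x=(x_1,\dots,x_r)$ of $\pi_0A$, we choose a map $R[t]=R[t_1,\dots,t_r]\to A$ with $t_i\mapsto x_i$, and write $A/\!\!/x=A\otimes_{R[t]}R$.

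\begin{lemma}\label{lem:noeth}
Assume that $A$ is derived $(x)$-complete and that $A/\!\!/x$ is almost perfect over $R$. Then $A$ is Noetherian and $\pi_0A$ is $(x)$-adically complete.
\end{lemma}

\begin{proof}
By completeness, $A$ is an algebra over $P=R[[t]]$, and it is enough to show that each $\pi_iA$ is a finite $P$-module. We prove this for all connective derived $(t)$-complete $P$-modules $N$ such that $N\otimes_PR$ is almost perfect.

The module $\pi_0N$ is derived complete and $\pi_0N/(t)$ is finitely generated. By the derived Nakayama lemma, there is a map $P^{\oplus a}\to N$ which is surjective on $\pi_0$. Its fibre $N'$ satisfies the same hypotheses as $N$. Since $\pi_iN$ injects into $\pi_{i-1}N'$ for $i\geq1$, we conclude by induction on $i$.
\end{proof}

\begin{lemma}\label{lem:augmented}
Let $A\to B$ be a map of animated $R$-algebras which is surjective on $\pi_0$, with kernel $I$. Assume that $A$ is derived $I$-complete and that $B$ is an almost perfect $A$-module. Then $A\in\Int_{B/R}$.
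\end{lemma}

\begin{proof}
The fibre of $A\to B$ is connective and almost perfect, so $I$ is generated by finitely many elements $x$. The ring $K=A/\!\!/x$ is a perfect $A$-module with $\pi_0K=B$. We claim that each $\pi_iK$ is a finite $B$-module. If this holds in degrees less than $i$, then $\tau_{<i}K$ is a finite extension of almost perfect $B$-modules, and is therefore almost perfect over $A$. The same is then true of $\tau_{\geq i}K$, so its lowest homotopy group $\pi_iK$ is finitely generated. This proves the claim. As $B$ is finite over $R$, Lemma \ref{lem:noeth} applies.
\end{proof}

\subsection{Functions on prestacks}
For a prestack $S$, we let $\cO(S)$ be the limit of the rings $C$ over all maps $\Spec(C)\to S$. This limit is taken in the derived $R$-algebras of \cite[Section 4.2]{Rak}. Their limits are computed on underlying modules, and the connective ones are the animated $R$-algebras. For every animated $R$-algebra $A$, we have
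\begin{equation}\label{eq:adjunction}
\Map(S,\Spec(A))\simeq\Map(A,\cO(S)).
\end{equation}

\begin{lemma}\label{lem:functions}
For every prestack $S$, the map $\cO(S)\to\Tot\,\cO(S\times X^{\bullet+1})$ is an equivalence.
\end{lemma}

\begin{proof}
Both sides send colimits in $S$ to limits. For affine $S$, the claim follows from Proposition \ref{prop:descent}.
\end{proof}

Given $A\in\Int_{B/R}$, we write $\Spf(A)\subseteq\Spec(A)$ for the subfunctor of those maps $A\to C$ which send $I_A$ to nilpotent elements of $\pi_0C$.

\begin{lemma}\label{lem:spf}
Let $A\in\Int_{B/R}$, and let $A'$ be an animated $A$-algebra which is almost perfect as an $A$-module. Then the map $A'\to\cO\big(\Spf(A)\times_{\Spec(A)}\Spec(A')\big)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_r$ generate $I_A$. The prestack in question is $\colim_m\Spec\big(A'/\!\!/(x_1^m,\dots,x_r^m)\big)$, so its ring of functions is the derived $I_A$-completion of $A'$. But $A'$ is already complete, as its homotopy groups are finite modules over the complete Noetherian ring $\pi_0A$.
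\end{proof}

\section{Galois algebroids}

We now attach an algebroid to each intermediate algebra. The goal of this section is the following half of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:ff}
The functor $\gal(B/-)\colon\Int_{B/R}^{\op}\to\LA_{B/R}$ is fully faithful and takes values in admissible algebroids.
\end{proposition}

\begin{construction}\label{con:gal}
Let $A\in\Int_{B/R}$. Since $A$ is Noetherian and $B$ is finite over $\pi_0A$, the map $A\to B$ is almost of finite presentation. By Theorem \ref{thm:BMN}(3), the formal completion
\[ \widehat Y_A=\Spec(A)^\wedge_X \]
is a formal moduli stack under $X$. We define $\gal(B/A)$ to be the algebroid corresponding to $\widehat Y_A$ under Theorem \ref{thm:BMN}(2).
\end{construction}

The stacks $\widehat Y_A$ are usually not formal schemes, because a point of $\Spec(A)$ with values in an imperfect field need not lift to $X$. They become formal schemes after multiplying by $X$.

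\begin{lemma}\label{lem:completion}
The map $\widehat Y_A\to\Spec(A)$ is the inclusion of the subfunctor of those points of $\Spf(A)(C)$ for which $X(C_{\red})$ is nonempty. In particular, $\widehat Y_A\times X^{\bullet+1}\simeq\Spf(A)\times X^{\bullet+1}$.
\end{lemma}

\begin{proof}
By Remark \ref{rem:radicial}(1), the set $X(C_{\red})$ has at most one element. Hence $\widehat Y_A(C)$ consists of the maps $A\to C$ for which $A\to C_{\red}$ factors through $B$. Such a map sends $I_A$ to nilpotent elements.

Conversely, suppose that $A\to C_{\red}$ factors through $\overline A=\pi_0A/I_A$ and that there is an $R$-algebra map $B\to C_{\red}$. Then the two resulting maps $\overline A\to C_{\red}$ agree, again by Remark \ref{rem:radicial}(1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ff}]
Combining Lemmas \ref{lem:functions}, \ref{lem:completion} and \ref{lem:spf} with Proposition \ref{prop:descent}, we find that
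\begin{equation}\label{eq:recover}
\cO(\widehat Y_A)\simeq\Tot\,\cO\big(\Spf(A)\times X^{\bullet+1}\big)\simeq\Tot(A\otimes_RB^\bullet)\simeq A.
\end{equation}
Let $S$ be a formal moduli stack under $X$. As $X\to S$ is an equivalence on reduced rings, every map $S\to\Spec(A)$ under $X$ lands in the subfunctor $\widehat Y_A$. By \eqref{eq:adjunction}, it follows that
\begin{equation}\label{eq:maps}
\Map_{X/}(S,\widehat Y_A)\simeq\Map_{X/}(S,\Spec(A))\simeq\Map_{/B}(A,\cO(S)).
\end{equation}
Taking $S=\widehat Y_{A'}$ and using \eqref{eq:recover} proves full faithfulness.

Dualising the transitivity sequence of $R\to A\to B$ identifies the fibre of the anchor of $\gal(B/A)$ with the dual of $B\otimes_AL_{A/R}$. This module is connective. It is almost perfect because it is the fibre of $L_{B/R}\to L_{B/A}$.
\end{proof}

\section{Integrating admissible algebroids}\label{sec:integration}

We complete the proof of Theorem \ref{thm:main} by showing:

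\begin{proposition}\label{prop:surj}
Let $\g$ be an admissible algebroid, and let $X\to S$ be the corresponding formal moduli stack. Then $A=\cO(S)$ is an intermediate algebra and $\g\simeq\gal(B/A)$.
\end{proposition}

\subsection{Base change}
We begin by noting that the product of two formal moduli stacks $S$ and $S'$, taken in prestacks under $X$, is again a formal moduli stack. Indeed, it clearly has deformation theory. The map $X\to S\times S'$ is an equivalence on reduced rings by Remark \ref{rem:radicial}(1). It is locally almost of finite presentation, because this holds for both maps in $X\to X\times X\to S\times S'$.

It follows that $S_\bullet=S\times X^{\bullet+1}$ is a simplicial object in formal moduli stacks.

\begin{lemma}\label{lem:basechange}
Let $S$ correspond to an admissible algebroid $\g$, and set $A_n=\cO(S_n)$. Then:
\begin{enumerate}
\item Each $A_n$ is an intermediate algebra with $\pi_0A_n\to B$ surjective, and $S_n\simeq\Spf(A_n)$.
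\item For each map $[m]\to[n]$, the induced map $A_m\otimes_{B^m}B^n\to A_n$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\fib(\rho)=M^\vee$ with $M$ connective and almost perfect. The formal moduli stack $X$ itself corresponds to the zero algebroid. The forgetful functor to pro-coherent modules over $L_{B/R}^\vee[1]$ preserves products. Hence the algebroid of $S_n$ has underlying module
\begin{equation}\label{eq:product}
\g\times_{L_{B/R}^\vee[1]}\underbrace{0\times_{L_{B/R}^\vee[1]}\cdots\times_{L_{B/R}^\vee[1]}0}_{n+1}\ \simeq\ \big(M\oplus L_{B/R}^{\oplus n}\big)^\vee.
\end{equation}
This is the dual of a connective almost perfect module. By Theorem \ref{thm:BMN}(4) and Lemma \ref{lem:augmented}, we have $S_n\simeq\widehat Y_{A'}$ for an intermediate algebra $A'$ with $\pi_0A'\to B$ surjective. Surjectivity implies that $\widehat Y_{A'}=\Spf(A')$, and \eqref{eq:recover} gives $A'\simeq A_n$. This proves (1).

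For (2), we use that $S_n\simeq S_m\times_{\Spec(B^m)}\Spec(B^n)$. Since $B^n$ is almost perfect over $B^m$, the claim follows from (1) and Lemma \ref{lem:spf}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Proposition \ref{prop:surj}]
By Lemma \ref{lem:functions}, we have $A\simeq\Tot(A_\bullet)$. Lemma \ref{lem:basechange}(2) says that $A_\bullet$ is a descent datum, so Proposition \ref{prop:descent} gives
\[ A\otimes_RB\ \xrightarrow{\ \simeq\ }\ A_0. \]
By Proposition \ref{prop:descent}(2), $A$ is connective, and is thus an animated $R$-algebra. The map $X\to S$ provides an augmentation $A\to B$, which is compatible with the augmentations of the $A_n$. Let $I\subseteq\pi_0A$ be its kernel and set $\overline A=\pi_0A/I$.

\medskip
\noindent\textit{An ideal of definition.}
We have
\begin{equation}\label{eq:quotient}
\pi_0A_0/I\pi_0A_0\cong\overline A\otimes_R^{\cl}B.
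\end{equation}
By Remark \ref{rem:radicial}(2), the ideal $I\pi_0A_0\subseteq I_{A_0}$ therefore contains a power of $I_{A_0}$. As $\pi_0A_0$ is Noetherian, we can choose finitely many elements $x=(x_1,\dots,x_r)$ of $I$ which generate $I\pi_0A_0$.

\medskip
\noindent\textit{Finiteness.}
The $x_i$ map into $I_{A_n}$ for all $n$. Hence each $A_n$ is derived $(x)$-complete, and so is the limit $A$. Put $K=A/\!\!/x$. Then $K\otimes_RB\simeq A_0/\!\!/x$ is a Noetherian animated ring whose $\pi_0$ is the finite $B$-algebra \eqref{eq:quotient}. It is thus almost perfect over $B$, and Proposition \ref{prop:descent}(1) shows that $K$ is almost perfect over $R$. By Lemma \ref{lem:noeth}, $A$ is Noetherian and $\pi_0A$ is $(x)$-adically complete.

The surjection $\pi_0K\to\overline A$ becomes an isomorphism after applying $-\otimes^{\cl}_RB$. Since $\Spec(B)\to\Spec(R)$ is surjective, $\pi_0K$ and $\overline A$ have the same spectrum, and so $I/(x)$ is nilpotent. We conclude that $\pi_0A$ is $I$-adically complete, that is, $A\in\Int_{B/R}$.

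\medskip
\noindent\textit{Comparison.}
Under \eqref{eq:maps}, the identity of $A$ corresponds to a map $S\to\widehat Y_A$, and hence to a map of algebroids $\varphi\colon\g\to\gal(B/A)$. By Lemmas \ref{lem:completion} and \ref{lem:basechange}, the product of $S\to\widehat Y_A$ with $X$ is the inclusion
\[ \Spf(A_0)\ \subseteq\ \Spf(A)\times X \]
of subfunctors of $\Spec(A_0)\simeq\Spec(A)\times X$. It is an equality because $I_{A_0}$ and $I\pi_0A_0$ have the same radical. As in \eqref{eq:product} with $n=0$, this means that $\varphi$ induces an equivalence on the fibres of the anchor maps. Hence $\varphi$ is an equivalence on underlying pro-coherent modules, and therefore an equivalence.
\end{proof}

Theorem \ref{thm:main} follows by combining Propositions \ref{prop:ff} and \ref{prop:surj}.

\section{Intermediate covers}

In this section, we determine the algebroids of several classes of ordinary subrings.

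\subsection{Syntomic subrings}
Let $R\to B$ be purely inseparable. The underlying module of an admissible algebroid $\g$ is of the form $L_\g^\vee[1]$ for a unique almost perfect module $L_\g$. For $\g=\gal(B/A)$, we have $L_\g=L_{B/A}$.

\begin{definition}
An admissible algebroid $\g$ is \emph{balanced} at a prime $\fq\subset B$ if the localisation $(L_\g)_\fq$ is perfect, has Tor-amplitude in $[0,1]$, and has rank zero.
\end{definition}

\begin{lemma}\label{lem:balanced}
Let $A\in\Int_{B/R}$, and let $\fq\subset B$ be a prime with preimage $\fp\subset\pi_0A$. If $\gal(B/A)$ is balanced at $\fq$, then $B_\fq$ is a nonzero finite free $A_\fp$-module. In particular, $A_\fp$ is discrete and embeds into $B_\fq$.
\end{lemma}

\begin{proof}
As $\fq$ is the only prime above $\fp$, we have $B_\fq\simeq B\otimes_AA_\fp$, which is connective and almost perfect over $A_\fp$. Let $\kappa$ be the residue field at $\fp$ and set $F=B\otimes_A\kappa$. The ring $\pi_0F$ is local Artinian, and $L_{F/\kappa}$ is perfect of Tor-amplitude in $[0,1]$ and rank zero. Thus $F$ is quasi-smooth of virtual dimension zero over $\kappa$.

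By the local structure of quasi-smooth maps \cite[Section 2.3]{KR}, we can write $F\simeq Q/\!\!/(f_1,\dots,f_N)$, where $Q$ is the localisation of a polynomial ring over $\kappa$ in $N$ variables at a maximal ideal. Since $Q$ is regular of dimension $N$ and $Q/(f_1,\dots,f_N)$ is Artinian, the $f_i$ form a regular sequence. So $F$ is discrete.

Lifting a $\kappa$-basis of $F$ gives a map $A_\fp^{\oplus d}\to B_\fq$. Its cofibre is almost perfect and vanishes after tensoring with $\kappa$, so it is zero by Nakayama's lemma.
\end{proof}

\begin{proposition}\label{prop:syntomic}
The equivalence of Theorem \ref{thm:main} matches the $R$-subalgebras $A\subseteq B$ over which $B$ is syntomic with the admissible algebroids which are balanced at all primes.
\end{proposition}

\begin{proof}
The cotangent complex of a finite syntomic map is perfect of Tor-amplitude in $[0,1]$ and of rank zero. Conversely, suppose that $\gal(B/A)$ is balanced at all primes. By completeness, every maximal ideal of $\pi_0A$ contains $I_A$, and hence lies below a prime of $B$. Lemma \ref{lem:balanced} now shows that $A$ is a discrete subring of $B$ over which $B$ is flat. The proof of that lemma shows that the fibres are complete intersections.
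\end{proof}

\subsection{Schemes}
To globalise, we first describe the dependence on the base ring.

\begin{lemma}\label{lem:slice}
Let $\Lambda\to R$ be a map of Noetherian rings and let $R\to B$ be purely inseparable. Let $\ft\in\LA_{B/\Lambda}$ be the algebroid of the formal completion of $\Spec(R)$ along $\Spec(B)$. Then there is an equivalence
\[ \LA_{B/R}\simeq(\LA_{B/\Lambda})_{/\ft}. \]
It preserves underlying modules and takes the anchor to the map to $\ft\simeq L_{B/R}^\vee[1]$. It sends $\gal(B/A)$ to the algebroid of $\Spec(A)^\wedge_{\Spec(B)}$ formed over $\Lambda$.
\end{lemma}

\begin{proof}
An $R$-prestack is the same as a $\Lambda$-prestack with a map to $\Spec(R)$. Since $\Spec(R)$ has deformation theory, being a formal moduli stack under $\Spec(B)$ means the same from both points of view. Moreover, a map under $\Spec(B)$ from such a stack to $\Spec(R)$ factors uniquely through the formal completion. The claim now follows from Theorem \ref{thm:BMN}(2), as the relative tangent complex $T_{X/S}$ does not involve the base ring.
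\end{proof}

\begin{notation}\label{not:global}
Given a finite morphism $X\to Y$ of Noetherian schemes, write $\gal(X/Y)\in\LA_{X/\ZZ}$ for the algebroid of $Y^\wedge_X$. For a finite universal homeomorphism $X\to Z$, we set
\[ \LA_{X/Z}=(\LA_{X/\ZZ})_{/\gal(X/Z)}, \]
and call the map to $\gal(X/Z)\simeq L_{X/Z}^\vee[1]$ the anchor. By Lemma \ref{lem:slice}, this agrees with the previous definition in the affine case.
\end{notation}

\begin{proof}[Proof of Theorem \ref{thm:syntomic}]
By Chevalley's theorem, the affine opens of $X$ are exactly the preimages of the affine opens of $Z$. Syntomic intermediate covers satisfy Zariski descent. So do the algebroids satisfying (1)--(3), and $\gal(X/-)$ is compatible with restriction, see Theorem \ref{thm:BMN}(2). We may therefore assume that $X$ and $Z$ are affine.

If $\g\simeq L^\vee[1]$ with $L$ perfect, then the anchor is dual to a map $\lambda\colon L_{X/Z}\to L$, and its fibre is the dual of $\fib(\lambda)$. When $L$ is connective, $\fib(\lambda)$ is connective if and only if $\pi_0\lambda$ is surjective. Hence conditions (1)--(3) together say that $\g$ is admissible and balanced at all primes, and we can apply Proposition \ref{prop:syntomic}.

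Finally, assume that $X$ is regular. If $X\to Y$ is flat, then $Y$ is regular by faithfully flat descent. Conversely, a finite surjective morphism of regular schemes which is a homeomorphism is flat and a local complete intersection.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} describes the algebroids of arbitrary subalgebras as the admissible ones for which $\cO(S)$ is discrete and embeds into $B$. We do not give a criterion for this in terms of the anchor map alone.
\end{remark}

\subsection{Normal subrings}
Let $R\to B$ be purely inseparable, and assume that $B$ is a normal domain with fraction field $F$. In exponent one, normal subrings correspond to foliations which are saturated in the tangent sheaf. The following notion takes the place of this condition.

\begin{definition}
A map $\h\to\g$ of admissible algebroids is a \emph{generic equivalence} if $L_\g\otimes_BF\to L_\h\otimes_BF$ is an equivalence. An admissible algebroid $\g$ is \emph{saturated} if every generic equivalence $\h\to\g$ has a section.
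\end{definition}

\begin{corollary}\label{cor:normal}
The equivalence of Theorem \ref{thm:main} matches the normal $R$-subalgebras of $B$ with the saturated admissible algebroids which are balanced at the generic point.
\end{corollary}

\begin{proof}
Let $A\in\Int_{B/R}$ be such that $\gal(B/A)$ is balanced at the generic point. By Lemma \ref{lem:balanced}, the localisation of $A$ at $I_A$ is a subfield $E\subseteq F$. Then $A^\nu=B\cap E$ is a normal subalgebra with fraction field $E$, and $A\to A^\nu$ induces a generic equivalence of algebroids. If $\gal(B/A)$ is saturated, then $A\to A^\nu$ has a retraction in $\Int_{B/R}$. As subalgebras of $B$ have no nontrivial endomorphisms in $\Int_{B/R}$, we get $A\simeq A^\nu$.

Conversely, let $A\subseteq B$ be normal with fraction field $E$, so that $A=B\cap E$. Finite field extensions are syntomic, so $\gal(B/A)$ is balanced at the generic point. By Theorem \ref{thm:main}, any generic equivalence to $\gal(B/A)$ comes from a map $A\to A'$. The algebroid $\gal(B/A')$ is then also balanced at the generic point, and we let $E'\supseteq E$ be the associated field. Since $L_{F/E}\simeq L_{F/E'}$, we have $\Omega_{E'/E}=0$. As $E'/E$ is finite and purely inseparable, this forces $E'=E$. Thus $A'\to(A')^\nu=A$ is a retraction, which gives the required section.
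\end{proof}

\subsection{Indecomposable extensions}
We now justify Example \ref{ex:intro}. It shows that the regular covers in Theorem \ref{thm:syntomic} cannot all be obtained by iterating regular quotients of exponent one.

\begin{proposition}\label{prop:example}
The extension $A\subset B$ of Example \ref{ex:intro} is purely inseparable of degree $p^{2m}$ and exponent $2m$. There are exactly $2m-1$ normal rings strictly between $A$ and $B$, and none of them is regular.
\end{proposition}

\begin{proof}
Put $z=xy$, so that $uv=z^q$. Since $(u,v)B=(x^q,y^q)$, the ring $B$ is free of rank $q^2$ over the power series ring $A$. The identities
\[ x^{q^2}=u^q(1+uv)^{-1},\qquad y^{q^2}=v^q(1+uv) \]
show that $B^{q^2}\subseteq A$. As $1+uv$ is not a $p$-th power in $E=\Frac(A)$, the element $x$ has degree $q^2$ over $E$. Hence $\Frac(B)=E(x)$ has exponent $2m$, and there is exactly one intermediate field of each index $p^i$ with $0\leq i\leq 2m$. Each of these is the fraction field of exactly one normal intermediate ring.

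For $0\leq i,j\leq m$, consider the intermediate rings
\[ B_i=k[[x^{p^i},y^{p^i},z]],\qquad B_{m+j}=k[[u,v,z^{p^j}]]. \]
The two definitions of $B_m$ agree. The ring $B$ has generic degree $p^i$ over $B_i$, and $B_{m+j}$ has degree $p^{m-j}$ over $A$. Each of these rings is a two-dimensional quotient of the normal domain $k[[a,b,c]]/(ab-c^n)$, with $n=p^i$ or $n=p^{m-j}$ respectively, and is hence isomorphic to it. So $B_0,\dots,B_{2m}$ are all the normal intermediate rings, and only $B_0=B$ and $B_{2m}=A$ are regular.
\end{proof}

\section{Frobenius towers}

Let $B$ be an algebra of finite type over a perfect field $k$ of characteristic $p$. Write $\ft_e\in\LA_{B/k}$ for the algebroid of the formal completion of $\Spec(B^{(e)})$ along $\Spec(B)$. These algebroids form a sequence $\ft_0\to\ft_1\to\cdots$. We will deduce Theorem \ref{thm:towers} from Theorem \ref{thm:main} and the following observation.

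\begin{lemma}\label{lem:exhaust}
Taking products with the $\ft_e$ defines an equivalence
\[ \LA_{B/k}\ \xrightarrow{\ \simeq\ }\ \lim_e\,(\LA_{B/k})_{/\ft_e}, \]
where the transition functors are given by pullback. Its inverse sends $(\g_e)$ to $\colim_e\g_e$. Moreover, the fibre of $\g\times\ft_e\to\ft_e$ is the fibre of the anchor of $\g$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:BMN}(1), limits and filtered colimits of algebroids are computed in pro-coherent modules over $L_{B/k}^\vee[1]$. This gives the last assertion.

The fibre of the anchor of $\ft_e$ is the dual of $B\otimes_{B^{(e)}}L_{B^{(e)}/k}$. The relative Frobenius induces the zero map on cotangent complexes, as one sees from a simplicial resolution by polynomial rings. Hence the colimit of these fibres vanishes, and $\colim_e\ft_e$ is the terminal algebroid.

The functor in the lemma has the left adjoint $(\g_e)\mapsto\colim_e\g_e$. Filtered colimits of algebroids commute with finite limits, so the counit $\colim_e(\g\times\ft_e)\to\g$ is an equivalence. Given an object $(\g_e)$ of the limit, the transition maps induce equivalences between the fibres of the maps $\g_e\to\ft_e$. Thus each of these fibres is equivalent to the fibre of the anchor of $\colim_e\g_e$, and so the unit is an equivalence as well.
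\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:towers}]
Let $\mathcal C_e\subseteq(\LA_{B/k})_{/\ft_e}$ be the full subcategory of maps whose fibre is the dual of a connective almost perfect module. Pullback along $\ft_e\to\ft_{e+1}$ sends $\mathcal C_{e+1}$ to $\mathcal C_e$, and Lemma \ref{lem:exhaust} restricts to an equivalence $\LA^{\adm}_{B/k}\simeq\lim_e\mathcal C_e$.

Theorem \ref{thm:main} and Lemma \ref{lem:slice} give equivalences $\Int_{B/B^{(e)}}^{\op}\simeq\mathcal C_e$. All of them are induced by the same construction $A\mapsto\Spec(A)^\wedge_{\Spec(B)}$ over $k$. They therefore identify the restriction of scalars
\[ \Int_{B/B^{(e)}}^{\op}\longrightarrow\Int_{B/B^{(e+1)}}^{\op} \]
with the functor $\mathcal C_e\to\mathcal C_{e+1}$ given by composing with $\ft_e\to\ft_{e+1}$. Consequently, they also identify the right adjoints of these functors. The right adjoint of the second functor is pullback. That of the first is $A\mapsto A\otimes_{B^{(e+1)}}B^{(e)}$, which preserves intermediate algebras by Remark \ref{rem:radicial} and the finiteness of $B^{(e+1)}\to B^{(e)}$. Hence $\lim_e\mathcal C_e$ is the opposite of the $\infty$-category of Frobenius towers.
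\end{proof}

\appendix
\section{Partition Lie algebroid recollections}\label{app}

We state the results of \cite{BMN} used above, in the generality that we need. Let $R$ be a Noetherian ring and let $X$ be a Noetherian $R$-scheme.

An \emph{$R$-prestack} is an accessible functor from animated $R$-algebras to spaces. It \emph{has deformation theory} if it preserves limits of Postnikov towers and pullbacks along nilpotent extensions. A \emph{formal moduli stack under $X$} is a map $X\to S$ to an $R$-prestack with deformation theory which is locally almost of finite presentation and is an equivalence on reduced rings. The \emph{formal completion} of a map of prestacks $X\to Y$ is given by
\[ Y^\wedge_X(C)=Y(C)\times_{Y(C_{\red})}X(C_{\red}). \]
The stable $\infty$-category of pro-coherent sheaves is $\mathrm{QC}^\vee_X=\mathrm{Ind}(\mathrm{Coh}_X^{\op})$. It receives an exact contravariant functor $(-)^\vee$ from quasi-coherent complexes, which is fully faithful on almost perfect ones.

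\begin{theorem}[Brantner--Magidson--Nuiten]\label{thm:BMN}\leavevmode
\begin{enumerate}
\item The forgetful functor $\LA_{X/R}\to(\mathrm{QC}^\vee_X)_{/L_{X/R}^\vee[1]}$ is conservative and preserves limits and sifted colimits.
\item The shifted relative tangent complex $S\mapsto T_{X/S}[1]$ lifts to an equivalence between formal moduli stacks under $X$ and $\LA_{X/R}$. It is compatible with restriction to open subschemes, which on stacks is given by formal completion. Both sides are the limits of their values on the affine opens of $X$.
\item If $X\to Y$ is an almost finitely presented map to a derived $R$-scheme, then $Y^\wedge_X$ is a formal moduli stack under $X$. Its algebroid has anchor $L_{X/Y}^\vee[1]\to L_{X/R}^\vee[1]$.
\item Let $X=\Spec(B)$, and let $\g$ be an algebroid whose underlying module is the dual of a connective almost perfect module. Then $\g$ corresponds to $\Spec(A)^\wedge_X$ for a map $A\to B$ of animated $R$-algebras which is surjective on $\pi_0$, such that $A$ is derived complete along the kernel and $B$ is an almost perfect $A$-module.
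\end{enumerate}
\end{theorem}

Part (1) is contained in \cite[Theorem 3.1]{BMN}, part (2) in \cite[Theorem 1.7 and Section 5.2]{BMN}, and part (3) in \cite[Sections B.1 and B.3]{BMN}.

For part (4), the Koszul duality theorem \cite[Theorem 1.10]{BMN} writes $\g=\mathfrak D(A)$ with $A$ as stated, where the functor $\mathfrak D$ is fully faithful on such algebras. By \cite[Section 4.3]{BMN}, the formal moduli problem of $\g$ sends an Artinian extension $C$ of $B$ to
\[ \Map(\mathfrak D(C),\mathfrak D(A))\simeq\Map_{/B}(A,C). \]
Under \cite[Theorem 5.3]{BMN}, this functor corresponds to the stack $\Spec(A)^\wedge_X$.

\end{document}
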